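\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hdim}{dim_H}
\DeclareMathOperator{\lbdim}{\underline{\dim}_B}

\title{Pinned distance sets of full dimension below the $5/4$ threshold}
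\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every planar Borel set of Hausdorff dimension greater than $s_0=1.1930\ldots$ contains a point whose pinned distance set has Hausdorff dimension $1$. The previous threshold, due to Guth, Iosevich, Ou and Wang, was $5/4$. In the same range, we remove the Ahlfors-regularity assumption from Shmerkin's box-counting estimate for pinned distance sets. For sets of dimension $s\in(1,s_0]$ we find pinned distance sets of Hausdorff dimension at least $s-0.1931$, and of lower box-counting dimension at least $5s/6-\e$. The proofs combine a multiscale analysis of circular arcs, the high-low method, and the Katz--Tardos inequality.
\end{abstract}

\maketitle

\section{Introduction and main results}

Falconer's distance problem \cite{Falconer85} asks, in the plane, whether a Borel set $A$ with $\hdim(A)>1$ must determine a set of distances of positive length. Wolff \cite{Wolff99} proved this for $\hdim(A)>4/3$, and Guth, Iosevich, Ou and Wang \cite{GIOW20} for $\hdim(A)>5/4$. A proof of the full conjecture was recently released by OpenAI \cite{OpenAI26}; see also \cite{BIY26, ILLLR26}.

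This article is about the stronger conjecture for the \textbf{pinned distance sets}
\[
\dist(y,A)=\{|x-y|:x\in A\}.
\]
It predicts that if $\hdim(A)>1$, then $\hdim(\dist(y,A))=1$ for some $y\in A$. The theorem of \cite{OpenAI26} does not provide a pin, and as far as we know this conjecture is open. For general sets it is known when $\hdim(A)>5/4$, in which case one even gets positive length \cite{GIOW20}. Gan, Liu and Wu \cite{GLW26} recently reached the same threshold by another method. For $s=\hdim(A)\in(1,5/4]$, Liu \cite{Liu20} proved that $\sup_{y\in A}\hdim(\dist(y,A))\ge(4s-2)/3$. For $s$ near $1$, the successive lower bounds have been $2/3$ \cite{KeletiShmerkin19}, $29/42$ \cite{Shmerkin21}, $3/4$ \cite{Stull22}, and the bound $0.7813\ldots$ of Iosevich and Yavicoli \cite{IY26}. For the lower box-counting dimension $\lbdim$, the last paper obtains $\min\{(3s+1)/5,7/8\}$, and also $4/5+\eta_0$ with a non-explicit $\eta_0>0$.

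More can be said under regularity assumptions. A set $A\subset\R^2$ is \textbf{discrete $(s,C)$-Ahlfors regular at scale $2^{-N}$} if $C^{-1}2^{(N-k)s}\le|A\cap B(x,2^{-k})|\le C2^{(N-k)s}$ for all $x\in A$ and $0\le k<N$. Let $\cN(E,r)$ be the number of $r$-grid cubes that meet $E$. Building on work of Orponen \cite{Orponen17}, Shmerkin \cite[Theorem 1.1]{Shmerkin17} proved that if $A\subset[0,1]^2$ is contained in such a set, $s>1$ and $\gamma<1$, then
\begin{equation}\label{eq:main}
\bigl|\{y\in A:\cN(\dist(y,A),2^{-N})<2^{\gamma N}\}\bigr|\le 2^{(s-\e)N}
\end{equation}
for some $\e=\e(s,C,\gamma)>0$ and all large $N$. Later work treats Hausdorff dimension and Lebesgue measure, and replaces Ahlfors regularity by an upper bound on the packing dimension \cite{Shmerkin19, KeletiShmerkin19, FiedlerStull23, Liu26, GLW26}.

Here we go below $5/4$ with no regularity assumption. With $e$ the base of the natural logarithm, put
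\[
\alpha=\frac{10-3e}{24-7e}=0.3711\ldots,\qquad \beta=1-\alpha,\qquad s_0=1+\frac{\beta}{2+2\beta}=\frac{45-13e}{38-11e}=1.1930\ldots,
\]
and
\[
\Gamma(s)=\min\bigl\{1,\ \max\{5s/6,\ s+1-s_0\}\bigr\}.
\]
Thus $\Gamma(s)=1$ for $s\ge s_0$. We call $A$ \textbf{$(s,C)$-non-concentrated at scale $\delta$} if $|A\cap B(x,r)|\le C(r/\delta)^s$ for all $x$ and all $r\ge\delta$. This is just the upper half of Ahlfors regularity. Our first result is the following.

\begin{theorem}\label{thm:discrete}
Let $s\in(1,2]$, $C>1$ and $\gamma\in(0,1)$. There are $\e>0$ and $N_0\in\N$, depending only on $s,C,\gamma$, with the following property. Let $N\ge N_0$, and let $A\subset[0,1]^2$ be $(s,C)$-non-concentrated at scale $2^{-N}$. Then \eqref{eq:main} holds in each of these cases:
\begin{enumerate}
\item $\gamma<\Gamma(s)$ (which is automatic if $s\ge s_0$);
\item $A$ is contained in a discrete $(u,C)$-Ahlfors regular set at scale $2^{-N}$, with $u\le 3s-2$.
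\end{enumerate}
\end{theorem}

Shmerkin's theorem is the case $u=s$ of (2). The proof uses compactness and gives no values for $\e$ and $N_0$.

By an \textbf{$s$-Frostman measure} we mean a compactly supported probability measure on $\R^2$ with $\mu(B(x,r))=O(r^s)$.

\begin{corollary}\label{cor:box}
If $\mu$ is an $s$-Frostman measure with $s>1$, then
\[
\lbdim(\dist(y,\supp\mu))\ge\Gamma(s)>5/6\quad\text{for $\mu$-almost all }y.
\]
\end{corollary}

Our second result is about Hausdorff dimension. It allows the pins to come from a different set.

\begin{theorem}\label{thm:hausdorff}
Let $\mu$ be $s$-Frostman and $\nu$ be $s'$-Frostman, where $s,s'>1$, and put
\begin{equation}\label{eq:sbar}
\bar s=\frac{(1+2\beta)s+s'}{2+2\beta}.
\end{equation}
If $A$ is a Borel set with $\mu(A)>0$, then
\[
\hdim(\dist(y,A))\ge\min\{1,\ \bar s+1-s_0\}\quad\text{for $\nu$-almost all }y.
\]
\end{theorem}

\begin{corollary}\label{cor:hausdorff}
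Let $A\subset\R^2$ be a Borel set with $s=\hdim(A)>1$.
\begin{enumerate}
\item If $s>s_0$, then $\hdim(\dist(y,A))=1$ for some $y\in A$.
\item If $s\le s_0$, then $\sup_{y\in A}\hdim(\dist(y,A))\ge s+1-s_0>s-0.1931$.
\item Every Borel set of dimension greater than $1$ contains a point $y$ with $\hdim(\dist(y,A))>0.8069$.
\end{enumerate}
\end{corollary}

These results do not settle the pinned conjecture, since they leave the range $1<s\le s_0$ open. They also do not give positive length below $5/4$. See Remark \ref{rem:limits}.

The proofs draw on several sources. Counting distances through perpendicular bisectors that contain many pins goes back to Sz\'ekely \cite{Szekely97}. Solymosi and T\'oth \cite{SolymosiToth01} used the fact that the directions of these bisectors are averages of angles, and Katz and Tardos \cite{KatzTardos04} obtained the exponent $\alpha$ in the resulting additive problem. Bisectors appear in the fractal problem in \cite{Stull22, FiedlerStull23}. The closest work to ours is \cite{IY26}, where the Katz--Tardos inequality is already played against an upper bound for rich bisectors. Describing a measure by a Lipschitz function of the scale is an idea of Keleti and Shmerkin \cite{KeletiShmerkin19}. Our Proposition \ref{prop:branching} is a counterpart of the ball inflation step in \cite{Liu26, GLW26}.

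The new point is the way these ideas are combined. We follow the mass of a typical circular arc as a function of both its length and its thickness. Fix a thickness at which the pinned distance measures become more concentrated, and shorten the arc until it stops losing mass. One application of the high-low method shows that the arc can only lose mass at lengths which correspond to scales where the pins are sparse. By the Frostman condition, the pins must then be abundant at coarser scales. A second application shows that abundant pins have few rich bisectors, while the Katz--Tardos inequality produces many. Any positive exponent of concentration is enough for this argument, which is why it yields full dimension.

Section \ref{sec:prelim} contains notation and the two basic tools. Section \ref{sec:profiles} introduces the profile of a pair of measures, and Section \ref{sec:rough} proves the main inequalities for profiles. We deduce Theorem \ref{thm:discrete} and Corollary \ref{cor:box} in Section \ref{sec:discrete}, and Theorem \ref{thm:hausdorff} and Corollary \ref{cor:hausdorff} in Section \ref{sec:two-sets}.

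\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Balls are closed, $\|\lambda\|$ is the total mass of a measure $\lambda$, and $a^+=\max\{a,0\}$. Constants in $O(\cdot)$ are absolute unless a subscript is shown. For $\theta\in\R$ let $\pi_\theta(z)=z\cdot(-\sin\theta,\cos\theta)$, and let
\[
T(z,\theta,r)=\{z':|\pi_\theta(z'-z)|\le r\}
\]
be the strip of half-width $r$ through $z$ in direction $\theta$. Directions of lines are taken in $[-\pi/2,\pi/2)$.

Given a small $\delta>0$ and $a\in[0,1]$, let $\cD_a$ be the partition of $\R$ or $\R^2$ into dyadic cubes whose side lies in $(\delta^a/4,\delta^a/2]$. These cubes have diameter at most $\delta^a$. The one containing $z$ is $D_a(z)$. Shannon entropy is denoted by $H$.

\subsection{Sums along rows}

The following is the only non-classical result that we use without proof.

\begin{theorem}[Katz and Tardos {\cite[Corollary 5]{KatzTardos04}}]\label{thm:KT}
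For every $\alpha'\in(0,\alpha)$ there are $q\in\N$ and $c>0$ such that every real $n\times q$ matrix $(a_{ij})$ with $nq$ distinct entries satisfies
\[
|\{a_{ij}+a_{ij'}:1\le i\le n,\ 1\le j<j'\le q\}|\ge c\,n^{\alpha'}.
\]
\end{theorem}

\begin{remark}\label{rem:KT}
After decreasing $c$, it is enough to assume that no number occurs in two different rows. Indeed, if at least half of the rows have no repeated entry, we apply the theorem to those rows. Otherwise at least $n/2$ rows have a repeated entry $a$, and the corresponding sums $2a$ are all different.
\end{remark}

\subsection{Heavy strips}

The next lemma is a form of the high-low lemma of Guth, Solomon and Wang \cite{GSW19}.

\begin{lemma}\label{lem:high-low}
Let $\lambda$ be a finite measure on $B(0,2)$, and let $0<r\le1$, $S\ge40$ and $M>0$. Suppose $\lambda(B(z,r))\le a$ for all $z$. For $z\in B(0,2)$, let $\Theta(z)$ be the set of directions $\theta$ such that
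\[
\lambda(T(z,\theta,r))\ge M\qquad\text{and}\qquad\lambda(T(z,\theta,Sr))\le SM/40.
\]
Then
\[
\int\cN(\Theta(z),r)\,d\lambda(z)=O\Bigl(\frac{S^2a}{rM}\,\|\lambda\|\Bigr).
\]
\end{lemma}

\begin{proof}
Fix a smooth even function $0\le\psi\le1$, equal to $1$ on $[-10,10]$ and supported on $[-11,11]$. Put $R=Sr/20$ and
\[
\Phi(\theta,p)=\int\Bigl[\psi\Bigl(\frac{\pi_\theta z'-p}{r}\Bigr)-\frac rR\,\psi\Bigl(\frac{\pi_\theta z'-p}{R}\Bigr)\Bigr]\,d\lambda(z').
\]
Considering $|\xi|\le1/R$ and $|\xi|\ge1/R$ separately, we see that
\[
|\xi|^{-1}\bigl|\widehat\psi(r|\xi|)-\widehat\psi(R|\xi|)\bigr|^2=O\bigl(R(1+r^2|\xi|^2)^{-2}\bigr).
\]
Plancherel's theorem in $p$ and polar coordinates therefore give
\begin{equation}\label{eq:L2}
\int_{-\pi}^{\pi}\int_\R|\Phi|^2\,dp\,d\theta=O(r^2R)\int\frac{|\widehat\lambda(\xi)|^2}{(1+r^2|\xi|^2)^2}\,d\xi=O(Ra\|\lambda\|).
\end{equation}
In the last step we used that $(1+r^2|\xi|^2)^{-2}$ is the Fourier transform of $r^{-2}K(\cdot/r)$, for a fixed bounded and rapidly decreasing function $K$.

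Call a square $I\times I'$ of the $r$-grid in the $(\theta,p)$-plane \emph{marked} if it contains a point $(\theta,\pi_\theta z)$ with $\theta\in\Theta(z)$. For any $(\theta',p)$ in this square and any $z'\in B(0,2)$, the numbers $\pi_{\theta'}z'-p$ and $\pi_\theta(z'-z)$ differ by at most $3r$. As $11R+3r\le Sr$, we get
\[
\Phi(\theta',p)\ge M-\frac{20}{S}\cdot\frac{SM}{40}=\frac M2.
\]
By \eqref{eq:L2}, there are $O(Sa\|\lambda\|/(rM^2))$ marked squares. All the points that mark a given square lie in $T(z,\theta,3r)$, where $(z,\theta)$ is any pair marking it. So their mass is at most $SM$. Summing over the marked squares proves the lemma.
\end{proof}

\begin{corollary}\label{cor:heavy}
Let $\lambda$ be a measure on $B(0,2)$ with $\|\lambda\|\le1$. Let $w\in(0,1]$, $J\in\N$ and $K>40^J$, and suppose $\delta^{-w/J}\ge40$. Put $v_j=jw/J$ and $a_j=\sup_z\lambda(B(z,\delta^{v_j}))$. Then there are sets of directions $\Theta_1(z),\dots,\Theta_J(z)$, for $z\in B(0,2)$, such that:
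\begin{enumerate}
\item if $\lambda(T(z,\theta,\delta^w))\ge K\delta^w$, then $\theta\in\Theta_j(z)$ for some $j$;
\item $\int\cN(\Theta_j(z),\delta^{v_j})\,d\lambda(z)=O_J\bigl(K^{-1}a_j\,\delta^{-2v_j-2/J}\|\lambda\|\bigr)$;
\item if $\theta\in\Theta_j(z)$, then $K\delta^{v_j}\le40^J$ and $\lambda(T(z,\theta,\delta^{v_{j-1}}))\le K\delta^{v_{j-1}}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $M_j=40^{j-J}K\delta^{v_j}$ and $S=\delta^{-w/J}$, so that $SM_j/40=M_{j-1}$. Let $\Theta_j(z)$ be the set of Lemma \ref{lem:high-low} with $r=\delta^{v_j}$ and $M=M_j$. Then (2) and (3) are immediate. For (1), take the least $j$ with $\lambda(T(z,\theta,\delta^{v_j}))\ge M_j$. It is not $0$, because $M_0>1$.
\end{proof}

\section{The profile of a pair of measures}\label{sec:profiles}

\subsection{Configurations}

We work along a sequence $\delta=\delta_n\to0$. Measures and sets may depend on $n$, which we suppress, while exponents do not. We write $U\lea V$ if $U\le\delta^{-o(1)}V$ as $n\to\infty$, uniformly over all the points and cubes involved. We write $U\approx V$ if $U\lea V\lea U$. We pass to subsequences freely.

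\begin{definition}
A \textbf{configuration} with exponents $s,s'>1$ is a sequence of pairs of probability measures, $\mu$ on $B((1,0),1/10)$ and $\nu$ on $B(0,1/10)$, such that
\[
\mu(B(z,r))\lea r^s,\qquad\nu(B(z,r))\lea r^{s'}\qquad\text{for all }z\in\R^2,\ r\in[\delta,1].
\]
\end{definition}

We fix a configuration until the end of Section \ref{sec:rough}. The letter $x$ always denotes a point of the first disc, and $y$ a point of the second (a pin). Let $\theta(x,y)\in[-1/4,1/4]$ be the argument of $x-y$. We have $4/5\le|x-y|\le6/5$, and by smoothness
\begin{equation}\label{eq:mixed}
\bigl|(|x-y|-|x'-y|)-(|x-y'|-|x'-y'|)\bigr|=O(|x-x'|\,|y-y'|).
\end{equation}

A set $\Omega$ of pairs $(x,y)$ is \textbf{large} if $(\mu\times\nu)(\Omega)\gea1$. It is \textbf{negligible} if $(\mu\times\nu)(\Omega)\le\delta^\eta$ for some $\eta>0$ and all large $n$. Its sections are denoted by $\Omega^y$ and $\Omega_x$.

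We will use the following diagonal argument several times. Suppose that $\{U>\delta^{-\eta}V\}$ is negligible for each $\eta>0$. Letting $\eta\to0$ slowly with $n$, we can remove at most half of the measure of a given large set so that $U\lea V$ on what is left. The same can be done for countably many inequalities at once.

The next lemma is a version of Orponen's radial projection theorem \cite{Orponen19}, in the form used in \cite{GIOW20}. It follows quickly from Corollary \ref{cor:heavy}.

\begin{lemma}\label{lem:thin}
For $w\in(0,1]$ and $\eta>0$, the pairs with $(\mu+\nu)(T(y,\theta(x,y),\delta^w))\ge\delta^{w-\eta}$ form a negligible set.
\end{lemma}

\begin{proof}
Apply Corollary \ref{cor:heavy} with $\lambda=(\mu+\nu)/2$ and $K=\delta^{-\eta}/2$. Each of the pairs in question has $\theta(x,y)\in\Theta_j(y)$ for some $j$, and by (3) we need only consider $j$ with $v_j\ge\eta$. Fix $y$ and an interval of length $\delta^{v_j}$ containing some $\theta\in\Theta_j(y)$. The points $x$ with $\theta(x,y)$ in this interval lie in $T(y,\theta,\delta^{v_{j-1}})$, so their mass is at most $2K\delta^{v_j-1/J}$. By (2), the pairs with $\theta(x,y)\in\Theta_j(y)$ have measure
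\[
\lea a_j\delta^{-v_j-3/J}\lea\delta^{(\min\{s,s'\}-1)\eta-3/J}.
\]
It remains to take $J$ large.
\end{proof}

\subsection{Profiles}

For $l,t\in[0,1]$ let
\[
W_{l,t}(x,y)=\bigl\{x':|x'-x|\le\delta^l,\ \bigl||x'-y|-|x-y|\bigr|\le\delta^t\bigr\}.
\]
If $t\le l$, this is the ball $B(x,\delta^l)$. Given a set $\Omega$ of pairs, an \textbf{$(l,t)$-arc} of $y$ is a nonempty set of the form $\{x\in\Omega^y\cap Q:|x-y|\in I\}$, where $Q\in\cD_l$ is a square and $I\in\cD_t$ is an interval.

\begin{lemma}\label{lem:profile}
Along a subsequence, every large set has a large compact subset $\Omega$ for which there are Lipschitz functions $m:[0,1]^2\to[0,3]$ and $G:[0,1]\to[0,3]$ with the following properties.
\begin{enumerate}
\item Uniformly in $(x,y)\in\Omega$ and $l,t,b,w\in[0,1]$,
\[
\mu(W_{l,t}(x,y))\approx\delta^{m(l,t)},\qquad\nu(B(y,\delta^b))\approx\delta^{G(b)},\qquad(\mu+\nu)(T(y,\theta(x,y),\delta^w))\lea\delta^w.
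\]
\item Each $y$ has $\lea\delta^{-m(l,t)}$ $(l,t)$-arcs, and the pins occurring in $\Omega$ meet $\lea\delta^{-G(b)}$ squares of $\cD_b$. If $(x,y)$ is drawn from the normalized restriction of $\mu\times\nu$ to $\Omega$, then
\[
\frac{H\bigl(D_l(x),D_t(|x-y|)\bigm|y\bigr)}{\log(1/\delta)}\to m(l,t),\qquad\frac{H(D_b(y))}{\log(1/\delta)}\to G(b).
\]
\item The functions $m$ and $G$ vanish at the origin and are nondecreasing in each variable. The function $m$ is $2$-Lipschitz in $l$ and $1$-Lipschitz in $t$, and $G$ is $2$-Lipschitz. For $l\le l'$ and $t\le t'$,
\begin{equation}\label{eq:submod}
m(l',t')+m(l,t)\le m(l',t)+m(l,t').
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We first treat rational parameters. The third estimate in (1) comes from Lemma \ref{lem:thin} and the diagonal argument. Next discard the negligible set where $\mu(B(x,\delta))<\delta^3$ or $\nu(B(y,\delta))<\delta^3$. The countably many numbers $\log_\delta\mu(W_{l,t}(x,y))$ and $\log_\delta\nu(B(y,\delta^b))$ then lie in $[0,3]$. Sort the pairs by the values of the first $J_n$ of these numbers, rounded to multiples of $1/J_n$. If $J_n\to\infty$ slowly, there are $\lea1$ classes, so one class is large. Let $\Omega$ be a compact subset with at least half of its measure. Along a subsequence all the rounded values converge, which gives (1).

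An $(l,t)$-arc of $y$ is contained in $W_{l,t}(x,y)$ for each of its points $x$, so it has mass $\lea\delta^{m(l,t)}$. If we choose one point in each arc, the sets $W_{l,t}(x,y)$ have bounded overlap, so there are $\lea\delta^{-m(l,t)}$ arcs. Moreover, by Jensen's inequality,
\[
\mathbb E\log\frac1{\mu(\Omega^y)}\le\log\frac1{(\mu\times\nu)(\Omega)}=o(\log(1/\delta)).
\]
These three facts give the entropy formula for $m$. The claims about $G$ in (2) are proved in the same way.

The Lipschitz bounds follow from the entropy formulas by counting subcubes. Inequality \eqref{eq:submod} holds because further conditioning on $D_{l'}(x)$ can only decrease
\[
H\bigl(D_{t'}(|x-y|)\bigm|D_t(|x-y|),D_l(x),y\bigr).
\]
Finally, extend $m$ and $G$ by continuity. The quantities in (1) are monotone in the parameters, so (1) holds uniformly for all real parameters. Hence so does (2).
\end{proof}

We fix such a set $\Omega$, and let $X$ and $Y$ be its projections to the first and second factor. Since $m$ and $G$ are continuous, the upper bounds in (1) remain true if the radii and widths are multiplied by constants. We will use this without comment. For instance, the third estimate in (1) shows that, for all $x,y$ and every interval $I$ of length $|I|\ge\delta$,
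\begin{equation}\label{eq:angles}
\mu\{x'\in\Omega^y:\theta(x',y)\in I\}\lea|I|,\qquad\nu\{y'\in\Omega_x:\theta(x,y')\in I\}\lea|I|.
\end{equation}

Put $F(l)=m(l,0)=m(l,l)$, so that $\mu(B(x,\delta^l))\approx\delta^{F(l)}$ for $x\in X$. Define
\[
f(t)=F(t)-t,\qquad g(t)=G(t)-t,\qquad k(t)=t-m(0,t),
\]
\[
\omega(t)=f(t)+k(t)=F(t)-m(0,t).
\]
The functions $f,g,k$ are $1$-Lipschitz and vanish at $0$, the function $k$ is nondecreasing, and
\begin{equation}\label{eq:frostman}
f(t)\ge(s-1)t,\qquad g(t)\ge(s'-1)t.
\end{equation}
We call $k$ the \textbf{defect}. At scale $\delta^t$, the pinned distance measure of $y$ has density about $\delta^{-k(t)}$ near $|x-y|$. Our aim is to bound $k(1)$.

\subsection{Local projections}

The following is the usual potential-theoretic argument for projections.

\begin{lemma}\label{lem:local}
Let $0\le a<a'\le1$ and $C\ge1$. Every large subset of $\Omega$ has a large subset on which
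\begin{align*}
\nu\bigl(B(y,\delta^a)\cap T(y,\theta(x,y),C\delta^{a'})\bigr)&\lea\delta^{a'+\min_{[a,a']}g},\\
\mu\bigl(B(x,\delta^a)\cap T(x,\theta(x,y)+\tfrac\pi2,C\delta^{a'})\bigr)&\lea\delta^{a'+\min_{[a,a']}f}.
\end{align*}
\end{lemma}

\begin{proof}
Fix $y\in Y$. A point $y'$ lies in $T(y,\theta,C\delta^{a'})$ only when $\theta$ is in an interval (modulo $\pi$) of length $O_C(\delta^{a'}/|y-y'|)$. By \eqref{eq:angles} and Fubini's theorem, the integral of the first left-hand side over $x\in\Omega^y$ is
\[
\lea\int_{B(y,\delta^a)}\min\Bigl\{1,\frac{\delta^{a'}}{|y-y'|}\Bigr\}\,d\nu(y')\lea\max_{v\in[a,a']}\delta^{a'-v+G(v)}.
\]
Now apply Markov's inequality and the diagonal argument. The second bound is proved in the same way, with the roles of $x$ and $y$ exchanged.
\end{proof}

\begin{corollary}\label{cor:linear}
If $0<l<l'\le\min\{2l,t\}$, then $m(l',t)-m(l,t)\le f(l')-\min_{[l,l']}f$.
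\end{corollary}

\begin{proof}
Since $l'\le2l$, the set $W_{l,l'}(x,y)$ lies in $B(x,\delta^l)\cap T(x,\theta(x,y)+\frac\pi2,O(\delta^{l'}))$. Lemma \ref{lem:local} gives $m(l,l')\ge l'+\min_{[l,l']}f$. By \eqref{eq:submod}, $m(l',t)-m(l,t)\le F(l')-m(l,l')$.
\end{proof}

\section{Rough scales}\label{sec:rough}

\begin{definition}
A number $t\in(0,1]$ is \textbf{rough} if $k(t')<k(t)$ for all $t'<t$. A number $\tau>0$ is a \textbf{slope bound} if $f'\le\tau$ and $g'\le\tau$ almost everywhere.
\end{definition}

Note that $1$ is always a slope bound. The main step of the paper is the following.

\begin{prop}\label{prop:rough}
For every rough $t$ there is $l=l(t)\in(0,t/2]$ such that, for every slope bound $\tau$,
\begin{gather}
\omega(a)\ge\omega(t)\quad\text{for all }a\in[l,t],\label{eq:A}\\
2\omega(t)\le\tau l+g(t-l)-g(t),\label{eq:B}\\
g(t-l)+f(l)-f(t)\le\beta(t-2l).\label{eq:C}
\end{gather}
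\end{prop}

We first derive the bounds on the defect that we need. The proof of the proposition occupies \S\S\ref{subsec:branching}--\ref{subsec:proof-rough}.

\subsection{Bounds on the defect}

\begin{prop}\label{prop:defect}
Let $\bar s$ be as in \eqref{eq:sbar}.
\begin{enumerate}
\item We always have $k(1)\le(s_0-\bar s)^+$.
\item If $f=g$, then $k(1)\le(1-5s/6)^+$.
\item If $s'=s$ and $3(s-1)$ is a slope bound, then $k(1)=0$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof (assuming Proposition \ref{prop:rough})]
If $k(1)>0$, then the first $t$ with $k(t)=k(1)$ is rough. So it suffices to bound $k$ at rough points. For $\Lambda>0$ put
\[
E_\Lambda=\max_{a\in[0,1]}\bigl(\Lambda k(a)+f(a)-a\bigr)\ge0.
\]
The function $f(a)-a$ is nonincreasing. Hence, if $E_\Lambda>0$, the first point where the maximum is attained is rough.

(1) Take $\Lambda=2\beta/(2\beta-1)$. Let $t$ be rough and $l=l(t)$. Adding \eqref{eq:B}, with $\tau=1$, to \eqref{eq:C} gives
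\begin{equation}\label{eq:sum}
2\omega(t)+g(t)+(f(l)-f(t))+(2\beta-1)l\le\beta t.
\end{equation}
Put $\Delta=k(t)-k(l)$. By \eqref{eq:A}, $f(l)-f(t)\ge\Delta$. Therefore
\[
l\ge\Lambda k(l)+f(l)-E_\Lambda\ge\Lambda k(l)+\Delta+f(t)-E_\Lambda.
\]
Substituting both bounds in \eqref{eq:sum}, we get
\begin{equation}\label{eq:final}
(2+2\beta)k(t)+(1+2\beta)f(t)+g(t)\le\beta t+(2\beta-1)E_\Lambda.
\end{equation}
Since $\beta=0.6288\ldots$ satisfies $\beta^2+\beta\ge1$, we have $(2+2\beta)/\beta\ge\Lambda$. Dividing \eqref{eq:final} by $\beta$ shows that $\Lambda k(t)+f(t)-t\le(2-1/\beta)E_\Lambda$ at every rough $t$. As $2-1/\beta<1$, this forces $E_\Lambda=0$. Now \eqref{eq:final} and \eqref{eq:frostman} give $k(t)\le(s_0-\bar s)t$.

(2) Because $l(t)\le t/2$, inequality \eqref{eq:C} remains true with $2/3$ in place of $\beta$. When $f=g$, adding it to \eqref{eq:B} with $\tau=1$ gives
\begin{equation}\label{eq:six}
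6\omega(t)+3f(l(t))+l(t)\le2t\qquad\text{for every rough }t.
\end{equation}
We will apply this at an earlier rough point. Fix a rough $t$, and let $a$ be the least number such that $\omega\ge\omega(t)$ on $[a,t]$. We have $a<t$ by \eqref{eq:A}, and $\omega(a)=\omega(t)$ because $\omega(0)=0<\omega(t)$. Put $\Delta=k(t)-k(a)>0$, so that $f(a)=f(t)+\Delta$.

For $\e\in(0,\Delta)$, let $t_1$ be the first point with $k(t_1)=k(a)+\e$. It is rough, and $a<t_1\le t-\Delta+\e$. Let $l_1=l(t_1)$. On $[l_1,t_1]$ we have $\omega\ge\omega(t_1)\ge\omega(t)$. It follows that
\[
l_1\ge a\ge6k(a)+f(a)-E_6,\qquad f(l_1)=\omega(l_1)-k(l_1)\ge f(a)-\e.
\]
Apply \eqref{eq:six} at $t_1$ and let $\e\to0$. This gives $6\omega(t)+4f(a)+6k(a)-E_6\le2(t-\Delta)$, that is,
\[
6k(t)+5f(t)\le t+E_6/2.
\]
As before this forces $E_6=0$. Then $k(t)\le(1-5s/6)t$ by \eqref{eq:frostman}.

(3) Let $\tau=3(s-1)$, and suppose that $t$ is rough. Since $g(t-l)\le\tau(t-l)$, inequality \eqref{eq:B} gives $2\omega(t)\le\tau t-g(t)\le2(s-1)t$. This is impossible, because $\omega(t)>f(t)\ge(s-1)t$.
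\end{proof}

\subsection{Arcs lose mass only where the pins are sparse}\label{subsec:branching}

\begin{prop}\label{prop:branching}
If $t$ is rough and $0<l<l'\le\min\{2l,t\}$, then
\[
m(l',t)-m(l,t)\le g(t-l')-\min_{[t-l',\,t-l]}g.
\]
\end{prop}

\begin{proof}
Put $\eta=l'-l$ and $b=t-l'$. Then $l+b=t-\eta$, $b+\eta=t-l$ and $2l+b\ge t$. Fix $\e\in(0,\eta)$. By \eqref{eq:submod} and roughness,
\begin{equation}\label{eq:rough-local}
m(l,t)-m(l,t-\e)\le m(0,t)-m(0,t-\e)<\e.
\end{equation}

\emph{Step 1: straightening the circles.} Let $Q\in\cD_l$ meet $X$ and let $P\in\cD_b$ meet $Y$. Choose $x_Q\in Q\cap X$ and $y_P\in P\cap Y$. Put $L=|x_Q-y_P|$ and $\mathbf e=(x_Q-y_P)/L$. For $x\in Q\cap X$ and $y\in P\cap Y$ write
\[
x=x_Q+\zeta(x)\mathbf e+\xi(x)\mathbf e^\perp,\qquad y=y_P+y_1\mathbf e+y_2\mathbf e^\perp,
\]
and set
\[
\chi(x)=\frac{|x-y_P|^2-L^2}{2L}=\zeta(x)+O(\delta^{2l}).
\]
Expanding the square and using $|y_1|\le\delta^b$, we find
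\begin{equation}\label{eq:expand}
|x-y|^2=|x_Q-y|^2+2(L-y_1)\chi(x)-2y_2\,\xi(x)+O(\delta^t).
\end{equation}
A \emph{window} for $P$ is a set $Z=\{x\in Q\cap X:\chi(x)\in I\}$, with $Q$ as above and $I\in\cD_{l+b}$. For each $P$, the windows partition $X$. Given a window, define $\Psi:Z\to B(0,2)$ and a direction $\vartheta(y)$ by
\[
\Psi(x)=\bigl(\delta^{-l}\xi(x),\ \delta^{-l-b}(\chi(x)-\min I)\bigr),\qquad\tan\vartheta(y)=\frac{\delta^{-b}y_2}{L-y_1}\in[-2,2].
\]
By \eqref{eq:expand}, for $x,x'\in Z$ and $y\in P\cap Y$,
\begin{equation}\label{eq:straight}
|x-y|^2-|x'-y|^2=c(y)\,\delta^{t-\eta}\,\pi_{\vartheta(y)}(\Psi(x)-\Psi(x'))+O(\delta^t),
\end{equation}
where $c(y)=2(L-y_1)/\cos\vartheta(y)$ lies between two positive absolute constants. Let $\lambda$ be the image under $\Psi$ of the restriction of $\mu$ to
\[
Z'=\{x\in Z:(x,y)\in\Omega\text{ for some }y\in P\}.
\]

\emph{Step 2: the high-low estimate.} By \eqref{eq:expand}, an $(l,t)$-arc of $y$ meets $O(1)$ windows for $D_b(y)$. So the arcs and windows together cut $\Omega^y$ into $\lea\delta^{-m(l,t)}$ pieces. We discard the pieces of small mass by the diagonal argument. This leaves a large set $\Omega_1\subset\Omega$ and a number $M\approx\delta^{m(l,t)}$ such that, for $(x,y)\in\Omega_1$, the piece of $\Omega^y$ containing $x$ has mass at least $M$. We may also assume that the first bound of Lemma \ref{lem:local} holds on $\Omega_1$, with $a=b$, $a'=t-l$ and a large absolute constant $C$.

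Let $r=C_0\delta^\eta$, where $C_0$ is a large absolute constant (chosen before $C$), and let $S=\delta^{-\e}$. Take $(x,y)\in\Omega_1\cap(Z\times P)$. The piece containing $x$ is a subset of $Z'$. So \eqref{eq:straight} gives
\[
\lambda(T(\Psi(x),\vartheta(y),r))\ge M,\qquad\lambda(T(\Psi(x),\vartheta(y),Sr))\lea\delta^{m(l,t-\e)}.
\]
By \eqref{eq:rough-local}, the second quantity is at most $SM/40$ for large $n$. In the notation of Lemma \ref{lem:high-low}, this says that $\vartheta(y)\in\Theta(\Psi(x))$.

Now let $x,x'\in Z'$ satisfy $|\Psi(x)-\Psi(x')|\le2r$, and choose $y\in P$ with $(x,y)\in\Omega$. Then
\[
|\xi(x)-\xi(x')|=O(\delta^{l'}),\qquad|\zeta(x)-\zeta(x')|=O(\delta^t+\delta^{2l})=O(\delta^{l'}).
\]
Also $\bigl||x-y|-|x'-y|\bigr|=O(\delta^t)$ by \eqref{eq:straight}. Hence $\lambda(B(z,r))\lea\delta^{m(l',t)}$ for every $z$. Lemma \ref{lem:high-low} yields
\begin{equation}\label{eq:few-slopes}
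\int_{Z'}\cN(\Theta(\Psi(x)),r)\,d\mu(x)\lea\delta^{m(l',t)-m(l,t)-\eta-2\e}\mu(Z).
\end{equation}

\emph{Step 3: counting pins.} Let $(x,y),(x,y')\in\Omega_1\cap(Z\times P)$, and suppose $|\vartheta(y)-\vartheta(y')|\le r$. In the frame $(\mathbf e,\mathbf e^\perp)$, the vector $x_Q-y$ has slope $-\delta^b\tan\vartheta(y)$. So the directions from $x_Q$ to $y$ and to $y'$ differ by $O(\delta^{t-l})$, and $y'\in T(y,\theta(x_Q,y),O(\delta^{t-l}))$. Moreover $|\theta(x_Q,y)-\theta(x,y)|=O(\delta^l)$, $|y-y'|\le\delta^b$ and $l+b\ge t-l$. It follows that
\[
y'\in B(y,\delta^b)\cap T(y,\theta(x,y),C\delta^{t-l}).
\]
Thus, for fixed $x$, each $r$-interval of values of $\vartheta$ accounts for pins of mass $\lea\delta^{t-l+g_*}$, where $g_*=\min_{[b,t-l]}g$. Together with \eqref{eq:few-slopes}, this gives
\[
(\mu\times\nu)(\Omega_1\cap(Z\times P))\lea\delta^{m(l',t)-m(l,t)+b+g_*-2\e}\mu(Z).
\]
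Sum over the windows, and then over the $\lea\delta^{-G(b)}$ squares $P$. Since $\Omega_1$ is large, we obtain $m(l',t)-m(l,t)\le g(b)-g_*+2\e$. Finally let $\e\to0$.
\end{proof}

\subsection{Heavy bisectors}\label{subsec:bisectors}

\begin{prop}\label{prop:bisectors}
Let $0<l<t\le1$, and suppose that $m(l_0,t)<m(l,t)$ for all $l_0<l$. Put $w=t-l$. Let $b\in[0,w)$, and suppose that
\[
\kappa:=w-b-\bigl(m(l,t)-m(l,l+b)\bigr)>0.
\]
Then there is $v\in(0,w-b]$ such that
\[
\kappa+g(b+v)-g(b)\le\beta(v-l)^+.
\]
\end{prop}

\begin{proof}
Fix $0<\e<\min\{l,\kappa/5\}$, $J\in\N$ and $\alpha'\in(0,\alpha)$. Put $l_0=l-\e$, and let $q$ be given by Theorem \ref{thm:KT}. By Ramsey's theorem there is $R$ such that every $J$-coloring of the pairs in $\{1,\dots,R\}$ has a monochromatic set of size $q$.

\emph{Step 1: random points on an arc.} Discard the $(l_0,t)$-arcs of small mass. This leaves a large set $\Omega_1\subset\Omega$ whose sections $\Omega_1^y$ are unions of $(l_0,t)$-arcs, each of mass $\gea\delta^{m(l_0,t)}$. Draw $(x_1,y)$ from the normalized restriction of $\mu\times\nu$ to $\Omega_1$. Then draw $x_2,\dots,x_R$ independently from the normalized restriction of $\mu$ to the arc containing $x_1$. Given $y$, the points $x_i$ are exchangeable. The law of $(x_1,x_2,y)$ has density $\lea\delta^{-m(l_0,t)}$ with respect to $\mu\times\mu\times\nu$. In particular,
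\begin{equation}\label{eq:separated}
\mathbb P(|x_1-x_2|\le\delta^l)\lea\delta^{m(l,t)-m(l_0,t)},
\end{equation}
and this probability tends to $0$ by hypothesis.

Write $\theta_i=\theta(x_i,y)$. Suppose that $|x_1-x_2|>\delta^l$. Let $\ell$ be the perpendicular bisector of $x_1$ and $x_2$, and let $\theta_\ell$ be its direction. Then
\begin{equation}\label{eq:bisector}
d(y,\ell)=\frac{\bigl||x_1-y|^2-|x_2-y|^2\bigr|}{2|x_1-x_2|}\le2\delta^w,\qquad\Bigl|\theta_\ell-\frac{\theta_1+\theta_2}2\Bigr|=O(\delta^w).
\end{equation}
For the second estimate, move $x_2$ along its ray from $y$ to the circle through $x_1$ centered at $y$. The point moves by at most $\delta^t$, so the chord turns by $O(\delta^{t-l})$. The bisector of the new chord has direction exactly $(\theta_1+\theta_2)/2$.

\emph{Step 2: most bisectors are heavy.} For $P\in\cD_b$ and $x_1\ne x_2$, call the triple $(x_1,x_2,P)$ \emph{light} if
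\[
\nu\{y'\in P\cap Y:d(y',\ell)\le2\delta^w\}\le\delta^{G(b)+w-b-\kappa+4\e}.
\]
We estimate the probability that $|x_1-x_2|>\delta^l$ and $(x_1,x_2,D_b(y))$ is light. Fix $P$ and $x_1$ such that $(x_1,y_0)\in\Omega$ for some $y_0\in P$. Suppose $x_2$ shares an $(l_0,t)$-arc with $x_1$, for some pin in $P$. Then $|x_1-x_2|\le\delta^{l_0}$, and \eqref{eq:mixed} gives $\bigl||x_1-y_0|-|x_2-y_0|\bigr|=O(\delta^{l_0+b})$. So all such $x_2$ lie in a set of mass $\lea\delta^{m(l_0,l_0+b)}$.

Now integrate in $y\in P$, using \eqref{eq:bisector} and lightness, then in $x_2$, then in $x_1$. Summing over the $\lea\delta^{-G(b)}$ squares $P$, we bound the probability by
\[
\lea\delta^{-m(l_0,t)+m(l_0,l_0+b)+w-b-\kappa+4\e}\le\delta^\e.
\]
Here we used the definition of $\kappa$, together with $m(l_0,t)\le m(l,t)$ and $m(l_0,l_0+b)\ge m(l,l+b)-3\e$.

\emph{Step 3: heavy bisectors have few directions.} Let $h_P$ be the homothety of ratio $\delta^{-b}/4$ that sends the center of $P$ to the origin. Let $\lambda_P$ be the image of $\delta^{\e-G(b)}\nu|_{P\cap Y}$ under $h_P$. For large $n$ we have $\|\lambda_P\|\le1$. Also $\lambda_P(B(z,\delta^v))\lea\delta^{G(b+v)-G(b)}$ for all $z$ and $v\in[0,w-b]$. If $y\in P$, $d(y,\ell)\le2\delta^w$ and $(x_1,x_2,P)$ is not light, then
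\[
\lambda_P\bigl(T(h_P(y),\theta_\ell,\delta^{w-b})\bigr)\ge K\delta^{w-b},\qquad\text{where }K=\delta^{5\e-\kappa}.
\]
Apply Corollary \ref{cor:heavy} to each $\lambda_P$, with $w-b$ in place of $w$. For $y\in P\cap Y$ abbreviate $\Theta_j(h_P(y))$ to $\Theta_j(y)$. Summing over $P$, we get
\begin{equation}\label{eq:upper}
\int_Y\cN(\Theta_j(y),\delta^{v_j})\,d\nu(y)\lea\delta^{-v_j+\kappa+g(b+v_j)-g(b)-5\e-2/J}.
\end{equation}

By Steps 1 and 2 and exchangeability, the following holds with probability tending to $1$. For every pair $i<i'$ there is $j$ such that $(\theta_i+\theta_{i'})/2$ is within $O(\delta^w)$ of $\Theta_j(y)$. Color the pair by the least such $j$. Let $\cE_j$ be the event that $(\theta_i+\theta_{i'})/2$ is within $O(\delta^w)$ of $\Theta_j(y)$ for all $1\le i<i'\le q$. By the choice of $R$ and exchangeability, some $j$ satisfies
\[
\mathbb P(\cE_j)\ge c_1:=\Bigl(2J\binom Rq\Bigr)^{-1}.
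\]
We fix such a $j$ along a subsequence, and write $v=v_j\in(0,w-b]$.

\emph{Step 4: averages of angles give many directions.} Write the law of $(x_1,\dots,x_q,y)$, restricted to $\cE_j$, as $d\sigma_y\,d\nu(y)$. Each marginal of $\sigma_y$ is at most $\mu|_{\Omega^y}/(\mu\times\nu)(\Omega_1)$. By \eqref{eq:angles},
\begin{equation}\label{eq:marginals}
\sigma_y\{\theta_i\in I\}\lea|I|\qquad\text{for }1\le i\le q\text{ and }|I|\ge\delta.
\end{equation}
In particular $\|\sigma_y\|\lea1$. So the pins $y\in Y$ with $\|\sigma_y\|\ge c_1/2$ have $\nu$-measure $\gea1$. Fix one of them.

Let $v_*=\min\{v,l_0\}$, and cover $[-1/4,1/4]$ by at most $\delta^{-v_*}$ disjoint intervals of length $\delta^{v_*}$. By \eqref{eq:marginals}, $\gea\delta^{-v_*}$ of these intervals $I$ satisfy $\sigma_y\{\theta_1\in I\}\ge c_1\delta^{v_*}/4$. Fix such an $I$. To each tuple in $\cE_j$ with pin $y$ and $\theta_1\in I$, attach the row of integers
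\[
\bigl(\lfloor\delta^{-v}\theta_1\rfloor,\dots,\lfloor\delta^{-v}\theta_q\rfloor\bigr).
\]
Choose a maximal family of these rows in which no integer occurs in two different rows. Let $n_I$ be its size. Every attached row contains one of the at most $qn_I$ integers used. So \eqref{eq:marginals} gives $\delta^{v_*}\lea n_I\delta^v$.

By Theorem \ref{thm:KT} and Remark \ref{rem:KT}, there are $\gea\delta^{-\alpha'(v-v_*)}$ different sums $p$ of two entries in a row. For each such sum, the angle $\delta^vp/2$ is within $O(\delta^v)$ of $\Theta_j(y)$, since $v\le w$. It is also within $O(\delta^{v_*})$ of $I$, since $|\theta_i-\theta_1|=O(\delta^{l_0})$. Hence each integer $p$ arises from $O(1)$ intervals $I$. Summing over $I$, we obtain
\[
\cN(\Theta_j(y),\delta^v)\gea\delta^{-v_*-\alpha'(v-v_*)}=\delta^{-v+(1-\alpha')(v-l_0)^+}.
\]
Comparing with \eqref{eq:upper} gives
\[
\kappa+g(b+v)-g(b)\le(1-\alpha')(v-l)^++6\e+2/J.
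\]
Let $\e\to0$, $J\to\infty$ and $\alpha'\to\alpha$, and take a limit point of the corresponding values of $v$. It satisfies the required inequality, and it is not $0$ because $\kappa>0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rough}}\label{subsec:proof-rough}

Let $t$ be rough, and define
\[
l=\min\{a\in[0,t]:m(a,t)=F(t)\}.
\]
Thus $\delta^l$ is the length below which an arc of thickness $\delta^t$ stops losing mass. We have $l>0$, since $F(t)-m(0,t)=\omega(t)>0$. Proposition \ref{prop:branching}, applied to the pair $(t/2,t)$, gives
\[
F(t)-m(t/2,t)\le g(0)-\min_{[0,t/2]}g=0.
\]
Hence $l\le t/2$.

For $a\in[l,t]$, inequality \eqref{eq:submod} shows that
\[
\omega(t)=m(a,t)-m(0,t)\le m(a,a)-m(0,a)=\omega(a).
\]
This is \eqref{eq:A}.

To prove \eqref{eq:B}, consider the Lipschitz functions $\varphi(a)=m(a,t)$ and $h(a)=g(t-a)$. Apply Corollary \ref{cor:linear} and Proposition \ref{prop:branching} on intervals $[a,a']$, and let $a'\downarrow a$. For almost every $a\in(0,t)$ we get
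\[
\varphi'(a)\le\tau,\qquad\varphi'(a)\le h'(a)^+,\qquad h'(a)\ge-\tau.
\]
Whatever the sign of $h'(a)$, these imply $2\varphi'(a)\le\tau+h'(a)$. Integrating over $[0,l]$ gives \eqref{eq:B}, because $\varphi(l)-\varphi(0)=\omega(t)$.

It remains to prove \eqref{eq:C}. Put $w=t-l$. For $b\in[0,w)$, let $\kappa(b)$ be the number $\kappa$ of Proposition \ref{prop:bisectors}. By \eqref{eq:submod} and roughness,
\[
\kappa(b)\ge k(t)-k(l+b)>0.
\]
The other hypothesis of that proposition holds by the minimality of $l$. So it applies for every $b\in[0,w)$. Also
\[
\kappa(0)=w-F(t)+F(l)=f(l)-f(t).
\]
Consider the closed set
\[
V=\{b\in[0,w]:\kappa(0)+g(b)\le\beta(b-l)^+\}.
\]
It is nonempty, by Proposition \ref{prop:bisectors} with $b=0$. Let $b=\max V$, and suppose that $b<w$. The same proposition gives $v\in(0,w-b]$ with $g(b+v)-g(b)\le\beta(v-l)^+$. Since $(b-l)^++(v-l)^+\le(b+v-l)^+$, we get $b+v\in V$, a contradiction. Therefore $w\in V$, which is \eqref{eq:C}. \qed

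\section{Proof of Theorem \ref{thm:discrete}, and consequences}\label{sec:discrete}

As in \cite{Shmerkin17}, it is enough to find a single good pin.

\begin{prop}\label{prop:one-pin}
Let $s\in(1,2]$ and $\gamma\in(0,1)$. There is $\e>0$ such that the following holds for $0<\delta<\e$. Let $A\subset[0,1]^2$ be a Borel set carrying a probability measure $\rho$ with $\rho(B(z,r))\le\delta^{-\e}r^s$ for all $z$ and all $r\in[\delta,1]$. Assume either that $\gamma<\Gamma(s)$, or that
\begin{equation}\label{eq:assouad}
\cN(A\cap B(z,R),r)\le\delta^{-\e}(R/r)^{3s-2}\qquad\text{for all }z\text{ and }\delta\le r\le R.
\end{equation}
Then $\cN(\dist(y,A),\delta)\ge\delta^{-\gamma}$ for some $y\in A$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:discrete} (assuming Proposition \ref{prop:one-pin})]
Let $\e$ be as in the proposition and $\delta=2^{-N}$. Let $A'$ be the set on the left of \eqref{eq:main}, and suppose $|A'|>\delta^{-s+\e/2}$. The normalized counting measure $\rho$ on $A'$ then satisfies $\rho(B(z,r))\le C\delta^{-\e/2}r^s$ for $r\ge\delta$. In case (2), counting points of the regular set in disjoint balls gives $\cN(A'\cap B(z,R),r)=O_C((R/r)^u)$ for $\delta\le r\le R$. So, for large $N$, the proposition applies to $A'$ in both cases. It produces $y\in A'$ with $\cN(\dist(y,A'),\delta)\ge\delta^{-\gamma}$, contrary to the definition of $A'$. The theorem follows, with $\e/2$ in place of $\e$.
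\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:one-pin}]
Suppose there is a sequence of counterexamples with $\e\to0$, and hence $\delta\to0$. We build from it a configuration with $f=g$.

Pigeonhole as in Lemma \ref{lem:profile}. This gives a compact set $E\subset A$ with $\rho(E)\gea1$, and numbers $F_0(a)$, such that $\rho(B(z,\delta^a))\approx\delta^{F_0(a)}$ for all $z\in E$ and each rational $a\in[0,1]$. Then $E$ meets $\lea\delta^{-F_0(a)}$ squares of $\cD_a$, and each of them has mass $\lea\delta^{F_0(a)}$.

By the Frostman bound there is $r_0\approx1$ such that all balls of radius $r_0$ have mass at most $\rho(E)/2$. So the pairs in $E\times E$ at distance at least $r_0$ have measure $\gea1$. Cover $[0,1]^2$ by $\lea1$ discs of radius $r_0/20$. Two of them, $U$ and $U'$, have centers at distance at least $9r_0/10$ and satisfy $\rho(E\cap U)\rho(E\cap U')\gea1$. Apply a similarity that takes their centers to $(1,0)$ and $0$. Its ratio is $\approx1$. The normalized images $\mu$ and $\nu$ of $\rho|_{E\cap U}$ and $\rho|_{E\cap U'}$ form a configuration with $s'=s$.

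Apply Lemma \ref{lem:profile} to $\supp\mu\times\supp\nu$. The mass bound for squares shows that $F,G\ge F_0$ at rational points. The bound on the number of squares and the entropy formulas show that $F,G\le F_0$ there. Hence $f=g$. Since $\cN(\dist(y,\supp\mu),\delta)\lea\delta^{-\gamma}$ for all $y\in\supp\nu$, the entropy formula also gives $m(0,1)\le\gamma$. That is, $k(1)\ge1-\gamma$.

On the other hand, parts (1) and (2) of Proposition \ref{prop:defect} give $k(1)\le1-\Gamma(s)$. This is a contradiction if $\gamma<\Gamma(s)$. If instead \eqref{eq:assouad} holds, the entropy formulas show that $F$ and $G$ are $(3s-2)$-Lipschitz. So $3(s-1)$ is a slope bound, and part (3) gives $k(1)=0$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:box}]
We may assume $\supp\mu\subset[0,1]^2$. Fix $0<\gamma<\Gamma(s)$, and let $\e$ be given by Proposition \ref{prop:one-pin}. Let $A_N$ be the Borel set of $y\in\supp\mu$ with $\cN(\dist(y,\supp\mu),2^{-N})<2^{\gamma N}$. For large $N$ we have $\mu(A_N)\le2^{-\e N/2}$, since otherwise the proposition would apply to the normalized restriction of $\mu$ to $A_N$. By the Borel--Cantelli lemma, $\lbdim(\dist(y,\supp\mu))\ge\gamma$ for $\mu$-almost all $y$. Now let $\gamma\uparrow\Gamma(s)$.
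\end{proof}

\section{Distances between two sets}\label{sec:two-sets}

\begin{proof}[Proof of Theorem \ref{thm:hausdorff}]
Restricting $\mu$ to a compact subset of $A$ and normalizing, we may assume $\supp\mu\subset A$. Given $y_0\in\supp\nu$, choose $x_0\in\supp\mu$ different from $y_0$, and consider the discs of radius $|x_0-y_0|/10$ about $x_0$ and $y_0$. Finitely many of the discs about the points $y_0$ cover $\supp\nu$. So, after restricting both measures and applying a similarity, we may assume that $\mu$ is supported on $B((1,0),1/10)$ and $\nu$ on $B(0,1/10)$.

Fix $0<\gamma<\min\{1,\bar s+1-s_0\}$. Let $\mu_y$ be the image of $\mu$ under $x\mapsto|x-y|$, and let
\[
\Omega(\delta)=\bigl\{(x,y):\mu_y(B(|x-y|,\delta))\ge\delta^\gamma\bigr\}.
\]
We claim that there is $\eta>0$ with $(\mu\times\nu)(\Omega(\delta))\le\delta^\eta$ for all small $\delta$. If not, $\Omega(\delta)$ is large along some sequence $\delta\to0$. Lemma \ref{lem:profile} then produces a profile with $m(0,1)\le\gamma$. So $k(1)\ge1-\gamma>(s_0-\bar s)^+$, contradicting Proposition \ref{prop:defect}(1).

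Apply the claim with $\delta=2^{-N}$, and use the Borel--Cantelli lemma and Fubini's theorem. For $\nu$-almost all $y$, the measure $\mu_y$ has lower local dimension at least $\gamma$ at $\mu_y$-almost every point. It is carried by $\dist(y,A)$, so $\hdim(\dist(y,A))\ge\gamma$ by the mass distribution principle. Letting $\gamma$ increase along a sequence completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hausdorff}]
By Frostman's lemma, a Borel set supports Frostman measures of every exponent smaller than its dimension. For (1) and (2), apply Theorem \ref{thm:hausdorff} with $\mu=\nu$ supported on $A$. Then $\bar s$ is their common exponent, which can be any number in $(1,\hdim(A))$. For (3), let $\nu$ be supported on the given set, and note that $\bar s+1-s_0>2-s_0>0.8069$.
\end{proof}

\begin{remark}\label{rem:limits}
The conclusion of Theorem \ref{thm:KT} is elementary for $q=3$ and exponent $1/3$, because three numbers are determined by their pairwise sums \cite{SolymosiToth01}. Using only this, all the proofs above go through with $\beta=2/3$ and $s_0=6/5$.

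In the other direction, Ruzsa \cite{Ruzsa04} showed that the exponent in Theorem \ref{thm:KT} cannot exceed $1/2$. Our formula for $s_0$ gives $7/6$ at $\alpha=1/2$. So the full pinned conjecture cannot be reached by improving this input alone.

Finally, Proposition \ref{prop:bisectors} needs $\kappa>0$ in order to make almost all the bisectors heavy. For this reason the argument detects only polynomial concentration, and does not give positive length.
\end{remark}

\end{document}
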